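\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,mathtools,enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Random walks on growing graphs]{Corrector estimates and a recurrence
dichotomy for random walks on growing graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random walks on networks whose conductances increase with time. With
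no geometric assumption, we show that such a walk is almost surely recurrent
if its Green series diverges and almost surely transient otherwise. We then
prove the integral test conjectured by Dembo, Huang and Sidoravicius: for
$d\geq3$, the simple random walk on growing domains of $\Z^d$ lying between two
balls of radii comparable to $h(t)$ is recurrent if and only if
$\int^\infty h(t)^{-d}\,\mathrm dt=\infty$, whatever the shape of the domains.
We also obtain a ratio limit theorem and Rayleigh monotonicity up to a
logarithmic factor. The proofs use forward and backward corrector
estimates resembling those developed for the kinetic Schr\"odinger problem.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Since P\'olya's work \cite{Polya}, the recurrence of random walks has been
studied through their Green function. An irreducible Markov chain returns to
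its starting point infinitely often, almost surely, exactly when the expected
number of returns is infinite. For a reversible chain this expectation is
proportional to an effective resistance, which can be estimated by the
principles of Thomson and Rayleigh \cite{LP}. The classical proofs of these
facts rely on time homogeneity. Dembo, Huang and Sidoravicius \cite{DHS} and
Amir, Benjamini, Gurel-Gurevich and Kozma \cite{ABGK} asked what remains of
them when the graph grows while the walker moves on it.

The basic example is a deterministic sequence
$D_0\subseteq D_1\subseteq\cdots$ of connected subsets of $\Z^d$, $d\geq3$. A
walker starts at the origin and at time $t$ jumps to a uniformly chosen
neighbour in $D_t$. Suppose that
\begin{equation}\label{eq:sandwich}
 B_{h(t)}\cap\Z^d\subseteq D_t\subseteq B_{Ah(t)}\cap\Z^d
\end{equation}
for a constant $A$ and a nondecreasing function $h\geq1$, where $B_r$ is the
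closed Euclidean ball of radius $r$ about the origin. If the walker had time to
reach equilibrium in $D_t$, it would be at the origin with probability of order
$h(t)^{-d}$. This suggests the following statement, which is
\cite[Conjecture 1.2]{DHS}:
\begin{equation}\label{eq:conj}\tag{DHS}
 \text{the walk is a.s. transient if }
 \int_0^\infty\frac{\mathrm dt}{h(t)^{d}}<\infty,
 \text{ and a.s. recurrent otherwise.}
\end{equation}
The main objective of this article is to prove \eqref{eq:conj}.

\subsection*{Recurrence in a growing environment}
There are two obstacles. First, \eqref{eq:sandwich} says nothing about the
part of $D_t$ between the two spheres. It may contain bottlenecks and long
tentacles, so the walk need not be close to equilibrium. Second, for a
time-inhomogeneous chain an infinite expected number of returns does not by
itself imply recurrence; see Remark \ref{rem:mixed}.

Earlier work on this question uses the geometry of the whole graph. In
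\cite{DHS} the test is proved for dilations of a fixed regular star-shaped set,
under conditions on the growth. Dembo, Huang, Morris and Peres \cite{DHMP}
obtain transience from isoperimetric inequalities by means of evolving sets.
Heat kernel bounds were proved by Huang \cite{Huang} under isoperimetric
conditions, and by Dembo, Huang and Zheng \cite{DHZ} under volume regularity
and Poincar\'e inequalities. None of these hypotheses follows from
\eqref{eq:sandwich}. To our knowledge \eqref{eq:conj} has remained open, and no
general zero--one law has been available for such walks.

Our approach has a parallel in a different subject. Chiarini, Conforti, Greco and Ren
\cite{CCGR} prove turnpike estimates for the kinetic Schr\"odinger problem by
attaching one corrector to the forward factor of the bridge and another to the
backward factor. They measure each in a norm in which it is dissipated, and
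close the two estimates against each other. We show that this scheme has a
counterpart for growing networks, and that it needs no geometric input.

\subsection*{Organisation}
Section \ref{sec:model} introduces the model. Sections \ref{sec:green} and
\ref{sec:rec} state the results on the Green function and on recurrence.
Section \ref{sec:prelim} collects elementary facts about the energy norms and
the Kolmogorov equations, and Section \ref{sec:proofs} contains the proofs.

\subsection{Random walks among increasing conductances}\label{sec:model}

Let $V$ be a countable set with a distinguished vertex $o$. For each
$t\in\N=\{0,1,\dots\}$ let $c_t\colon V\times V\to[0,\infty)$ be a
deterministic symmetric function, and set
\[
 \pi_t(x):=\sum_{y\in V}c_t(x,y),\qquad P_t(x,y):=\frac{c_t(x,y)}{\pi_t(x)} .
\]
We assume $\pi_t(x)>0$, giving isolated vertices a unit loop if necessary. We
write $\bbP_{s,x}$ for the law of the chain $(X_t)_{t\geq s}$ that starts from
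$X_s=x$ and uses $P_t$ for its step from time $t$ to time $t+1$. We put
$\bbP:=\bbP_{0,o}$.

\subsubsection{Assumptions}
\begin{enumerate}[label=(H\arabic*),ref=(H\arabic*)]
\item\label{H1} For $x\neq y$, the map $t\mapsto c_t(x,y)$ is nondecreasing.
We call its limit $c_\infty(x,y)$.
\item\label{H2} Every $x\in V$ satisfies $\sup_t\pi_t(x)<\infty$ and has
finitely many neighbours $y\neq x$ with $c_\infty(x,y)>0$. Moreover
$c_0(o,y)>0$ for some $y\neq o$.
\end{enumerate}
No monotonicity is required of the loops $c_t(x,x)$, and no laziness is
assumed. Simple random walk on a growing graph is the case in which $c_t$ is
the indicator of the edge set at time $t$.

For $t\in\N\cup\{\infty\}$, let $K_t$ be the set of vertices joined to $o$ by
edges of positive $c_t$-conductance. For $t\in\N$, let
$\vol(t):=\sum_{x\in K_t}\pi_t(x)\in(0,\infty]$.

\subsubsection{Green function and energy norms}
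For $0\leq s\leq T$ define
\[
 \Gamma_s^T(x,y):=\sum_{t=s}^{T-1}\frac{\bbP_{s,x}(X_t=y)}{\pi_t(y)},\qquad
 G_T:=\Gamma_0^T(o,o),\qquad G_\infty:=\lim_{T\to\infty}G_T .
\]
Up to constants, $G_T$ is the expected number of visits to $o$ before time $T$.

In what follows, test functions $u$ and signed measures $\sigma$ on $V$ are
finitely supported, and $\pair{\sigma}{u}:=\sum_x\sigma(x)u(x)$. We set
\begin{equation}\label{eq:norms}
 \cE_t(u):=\frac12\sum_{x\neq y}c_t(x,y)\bigl(u(x)-u(y)\bigr)^2,\qquad
 \norm{\sigma}_{-1,t}^2:=\sup_u\bigl\{2\pair{\sigma}{u}-\cE_t(u)\bigr\}
 \in[0,\infty].
\end{equation}
By Dirichlet's principle \cite[Chapter 2]{LP},
$R_t:=\norm{\delta_o}_{-1,t}^2$ is the effective resistance from $o$ to
infinity in the frozen network $c_t$, for $t\in\N\cup\{\infty\}$. That network
is recurrent at $o$ if and only if $R_t=\infty$.

\subsection{Long-time behaviour of the Green function}\label{sec:green}

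Our first result says that the single sequence $(G_T)$ governs the Green
function for all starting times, starting points and targets.

\begin{theorem}[Uniform Green function estimates]\label{thm:green}
Assume \ref{H1} and \ref{H2}. For all $0\leq s\leq T$ and $x\in V$,
\begin{equation}\label{eq:restart}
 \Gamma_s^T(x,o)\leq 4\,G_T .
\end{equation}
Moreover, for all $s\in\N$ and $x,y\in K_s$,
\begin{equation}\label{eq:ratio}
 \sup_{T>s}\Bigl|\sqrt{\Gamma_s^T(x,y)}-\sqrt{G_T}\Bigr|<\infty .
\end{equation}
In particular, if $G_\infty=\infty$ then $\Gamma_s^T(x,y)/G_T\to1$ as
$T\to\infty$.
\end{theorem}

For a fixed network, the last assertion is Doeblin's ratio limit theorem
\cite{Doeblin}. The next result bounds $G_T$ in terms of the conductances. Its
second part is a form of Thomson's principle in which the test flow runs from
$o$ to a moving target $\nu_t$.

\begin{theorem}[Bounds on the Green series]\label{thm:thomson}
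Assume \ref{H1} and \ref{H2}.
\begin{enumerate}[label=(\roman*)]
\item For all $T\geq1$,
\begin{equation}\label{eq:volume}
 G_T\geq\frac12\sum_{t<T}\frac1{\vol(t)} .
\end{equation}
\item Let $(\nu_t)_{t\in\N}$ be finitely supported signed measures and put
$\nu_{-1}:=\delta_o$. For all $T\geq1$,
\begin{equation}\label{eq:thomson}
 \sqrt{G_T/2}\leq
 \biggl(\sum_{t<T}\sum_{x\in V}\frac{\nu_t(x)^2}{\pi_t(x)}\biggr)^{1/2}
 +2\sum_{t<T}\norm{\nu_t-\nu_{t-1}}_{-1,t}.
\end{equation}
\item We have $R_\infty/2\leq G_\infty\leq 2R_0$.
\end{enumerate}
\end{theorem}

\subsection{Recurrence and transience}\label{sec:rec}

\subsubsection{The dichotomy}
We call the walk \emph{recurrent} if $\bbP$-almost surely it visits every
vertex of $K_\infty$ infinitely often. We call it \emph{transient} if
$\bbP$-almost surely it visits every vertex finitely often.

\begin{theorem}[Recurrence dichotomy]\label{thm:dichotomy}
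Assume \ref{H1} and \ref{H2}. The walk is recurrent if $G_\infty=\infty$ and
transient if $G_\infty<\infty$.
\end{theorem}

\begin{remark}\label{rem:mixed}
The dichotomy fails for nonincreasing conductances. On $V=\N$ with $o=0$, let
$c_t(n,n+1)=2^{n+1}$ for $t\leq n$ and $c_t(n,n+1)=1$ for $t>n$. With
probability $\prod_{t\geq1}(1+2^{-t-1})^{-1}\in(0,1)$ we have $X_t=t$ for all
$t$. Otherwise the walk eventually sees only unit conductances, and it returns
to $o$ infinitely often.
\end{remark}

\subsubsection{Growing domains}

\begin{theorem}[Integral test]\label{thm:domains}
Let $d\geq3$, and let $(D_t)$ be a nondecreasing sequence of connected
subgraphs of $\Z^d$, each containing an edge at the origin. Suppose that $D_t$
contains all vertices and edges of the cube $[-r(t),r(t)]^d$, where
$r\colon\N\to\N$ is nondecreasing. Then the simple random walk on $(D_t)$
started at the origin satisfies, for all $T\geq1$,
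\begin{equation}\label{eq:domains}
 \frac1{4d}\sum_{t<T}\frac1{|D_t|}\;\leq\;
 \bbE\bigl[\#\{t<T:X_t=0\}\bigr]\;\leq\;
 C_d\biggl(1+\sum_{t<T}\frac1{(1+r(t))^d}\biggr),
\end{equation}
where $|D_t|$ is the number of vertices and $C_d$ depends only on $d$. The
walk is recurrent if $\sum_t|D_t|^{-1}=\infty$ and transient if
$\sum_t(1+r(t))^{-d}<\infty$. In particular, \eqref{eq:conj} holds for every
sequence satisfying \eqref{eq:sandwich}.
\end{theorem}

The outer ball in \eqref{eq:sandwich} is thus needed only to bound the number
of vertices. Since loops are unrestricted, the theorem and its proof apply
equally to the walk that picks one of the $2d$ directions and stays put if the
corresponding edge is missing.

\subsubsection{Comparison of networks}
Theorem \ref{thm:thomson}(iii) and Theorem \ref{thm:dichotomy} immediately give
the following statement. It was conjectured in \cite[Conjecture 7.1]{ABGK} and
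proved there for trees; see also \cite[Conjecture 1.10]{DHS}.

\begin{corollary}\label{cor:static}
Assume \ref{H1} and \ref{H2}. If the frozen network $c_\infty$ is recurrent at
$o$, the walk is recurrent. If the frozen network $c_0$ is transient at $o$,
the walk is transient.
\end{corollary}

\begin{remark}\label{rem:priority}
We have a recollection, which we could not verify, that Corollary
\ref{cor:static} was announced in a 2026 preprint of R.~Li and J.~Park. We
therefore claim no priority for it, for Theorem \ref{thm:thomson}(iii), or for
the one-step energy inequalities behind them. Corollary \ref{cor:static} says
nothing when $c_0$ is recurrent and $c_\infty$ is transient. This is the
situation in \eqref{eq:sandwich} whenever $h$ is unbounded, and it is the one
addressed by Theorems \ref{thm:green}, \ref{thm:dichotomy}, \ref{thm:domains}
and \ref{thm:rayleigh}.
\end{remark}

It is also conjectured in \cite[Conjecture 1.8]{DHS} that transience passes
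from a growing graph to any larger growing graph of bounded degree. We do not
settle this conjecture, but we prove it up to a logarithm.

\begin{theorem}[Rayleigh monotonicity up to a logarithm]\label{thm:rayleigh}
Let $(c_t)$ and $(c'_t)$ satisfy \ref{H1} and \ref{H2}. Suppose that
$c_t(x,y)\leq c_t'(x,y)$ for $x\neq y$, and that
$\pi_t(x)\leq\min\{\pi_{t+1}(x),\pi'_t(x)\}$ for $x\in K_t$. Then
\begin{equation}\label{eq:rayleigh}
 G'_T\leq 72\,(2+\log_2T)\,G_T\qquad\text{for all }T\geq1 .
\end{equation}
Moreover, the walk associated with $(c_t')$ is transient as soon as, for some
$\varepsilon>0$,
\begin{equation}\label{eq:margin}
 \sum_{x\in V}\frac{\bbP(X_t=x)^2}{\pi_t(x)}
 =O\Bigl(\frac1{t(\log t)^{2+\varepsilon}}\Bigr).
\end{equation}
\end{theorem}

The hypotheses on $\pi_t$ and $\pi_t'$ hold automatically for simple random
walks on nested growing graphs. For comparison, transience of the walk
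associated with $(c_t)$ implies that the left-hand side of \eqref{eq:margin} is
summable; see \eqref{eq:forward}.

\medskip
\paragraph{\bf Proof strategy}
Fix a horizon $T$. Let $\mu_t$ be the law of $X_t$ under $\bbP$, and put
\begin{equation}\label{eq:fg}
 f_t:=\mu_t/\pi_t,\qquad g_t^T:=\Gamma_t^T(\cdot,o).
\end{equation}
The measure $f_s\,g_s^T\,\pi_s$ is a weighted sum of the time-$s$ marginals of
the bridges from $o$ to $o$. It resembles the $fg$-decomposition in
\cite{CCGR}. We attach to its two factors the \emph{correctors}
\begin{equation}\label{eq:correctors}
 \varphi(t):=\norm{\delta_o-\mu_t}_{-1,t}^2,\qquad
 \psi^T(t):=\cE_t(g_t^T).
\end{equation}
The correctors of \cite{CCGR} are Fisher informations, computed in two norms
that are twisted, following Villani \cite{Villani}, to compensate for the
degeneracy of the noise. Ours are quadratic, and the difficulty is the motion
of the network. We therefore use two dual norms that move with it: the first
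decreases as $t$ increases and the second decreases as $t$ decreases. The
growth of the network then helps each corrector in its own direction of time.
Energy estimates in such norms are classical for diffusion equations; see for
instance \cite{Brezis}.

This gives $\varphi(s)\leq2G_s$ and $\psi^T(s)\leq2g_s^T(o)$. The second bound
involves the unknown value $g_s^T(o)$. As in the treatment of the boundary
terms in \cite{CCGR}, we close the estimate by pairing the two correctors at an
intermediate time and absorbing the unknown. The result is \eqref{eq:restart},
which replaces the renewal property of a homogeneous chain.

\section{Preliminaries}\label{sec:prelim}

From now on \ref{H1} and \ref{H2} are in force.

\subsection{On the assumptions}
The sets $K_t$ increase to $K_\infty$. The measure $\mu_t$ is supported on a
finite subset of $K_t$, and $g_t^T$ is finitely supported. If $y\in K_s$, then
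$y$ has a neighbour other than itself at time $s$. Hence $\pi_t(y)$ is bounded
above and below by positive constants for $t\geq s$, and $\Gamma_s^T(x,y)$ is
comparable to the expected number of visits to $y$ during $[s,T)$. Note also
that $G_T\geq G_1=1/\pi_0(o)>0$ for $T\geq1$. Finally, if $x\in K_s$, the
shifted family $(c_{s+t})_{t\in\N}$ with distinguished vertex $x$ again
satisfies \ref{H1} and \ref{H2}.

\subsection{Energy norms}
Write
\[
 \norm{u}_t^2:=\sum_x\pi_t(x)u(x)^2,\qquad
 \Delta_tu(x):=\sum_yc_t(x,y)\bigl(u(x)-u(y)\bigr).
\]
The bilinear form associated with $\cE_t$ is $\pair{\Delta_tu}{v}$. Since
\[
 2\norm{u}_t^2-\cE_t(u)=\frac12\sum_{x,y}c_t(x,y)\bigl(u(x)+u(y)\bigr)^2 ,
\]
we have
\begin{equation}\label{eq:parity}
 \cE_t(u)\leq2\norm{u}_t^2\quad\text{for all }u,\qquad
 \cE_t(u)\leq\norm{u}_t^2\quad\text{for }u\geq0 .
\end{equation}
The second inequality is the reason why no laziness is needed.

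By homogeneity, $\norm{\sigma}_{-1,t}$ is the best constant in the inequality
\begin{equation}\label{eq:dual}
 |\pair{\sigma}{u}|\leq\norm{\sigma}_{-1,t}\,\cE_t(u)^{1/2}.
\end{equation}
It therefore satisfies the triangle inequality, and it vanishes only for
$\sigma=0$. By \ref{H1},
\begin{equation}\label{eq:mono}
 \cE_t(u)\leq\cE_{t+1}(u),\qquad
 \norm{\sigma}_{-1,t+1}\leq\norm{\sigma}_{-1,t}.
\end{equation}
The Cauchy--Schwarz inequality along a path shows that
$\norm{\delta_x-\delta_y}_{-1,t}<\infty$ for $x,y\in K_t$. Thus
$\norm{\sigma}_{-1,t}<\infty$ whenever $\sigma$ has total mass zero and finite
support in $K_t$. Lastly, substituting $u+v$ for $u$ in \eqref{eq:norms} gives,
for finitely supported $v$,
\begin{equation}\label{eq:shift}
 \norm{\sigma+\Delta_tv}_{-1,t}^2
 =\norm{\sigma}_{-1,t}^2+2\pair{\sigma}{v}+\cE_t(v).
\end{equation}

\subsection{The forward and backward equations}
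With the notation \eqref{eq:fg} we have $G_T=\sum_{t<T}f_t(o)=g_0^T(o)$ and
$g_T^T=0$. The Markov property gives
$\mu_{t+1}(y)=\sum_xf_t(x)c_t(x,y)$ and, for $t<T$,
$g_t^T=P_tg_{t+1}^T+\delta_o/\pi_t$. Equivalently,
\begin{equation}\label{eq:kolmogorov}
 \mu_{t+1}=\mu_t-\Delta_tf_t,\qquad
 \pi_t\,(g_t^T-g_{t+1}^T)=\delta_o-\Delta_tg_{t+1}^T .
\end{equation}
It also gives the identity that links the two factors,
\begin{equation}\label{eq:pairing}
 \pair{\mu_s}{g_s^T}=G_T-G_s\qquad(0\leq s\leq T).
\end{equation}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Corrector estimates}

\begin{lemma}[Forward corrector]\label{lem:forward}
For every finitely supported signed measure $\eta$ and all $0\leq r\leq T$,
\begin{equation}\label{eq:forwardgen}
 \norm{\eta-\mu_T}_{-1,T}^2+\sum_{t=r}^{T-1}\norm{f_t}_t^2
 \leq\norm{\eta-\mu_r}_{-1,r}^2+2\sum_{t=r}^{T-1}\pair{\eta}{f_t}.
\end{equation}
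In particular,
\begin{equation}\label{eq:forward}
 \varphi(T)+\sum_{t<T}\norm{f_t}_t^2\leq2G_T .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:kolmogorov}, $\eta-\mu_{t+1}=(\eta-\mu_t)+\Delta_tf_t$. We apply
\eqref{eq:mono}, then \eqref{eq:shift}, and then \eqref{eq:parity} with
$f_t\geq0$. Since $\pair{\mu_t}{f_t}=\norm{f_t}_t^2$, this gives
\begin{align*}
 \norm{\eta-\mu_{t+1}}_{-1,t+1}^2
 &\leq\norm{\eta-\mu_t}_{-1,t}^2+2\pair{\eta}{f_t}
   -2\norm{f_t}_t^2+\cE_t(f_t)\\
 &\leq\norm{\eta-\mu_t}_{-1,t}^2+2\pair{\eta}{f_t}-\norm{f_t}_t^2 .
\end{align*}
Iterating yields \eqref{eq:forwardgen}. For \eqref{eq:forward} take $r=0$ and
$\eta=\delta_o=\mu_0$.
\end{proof}

\begin{lemma}[Backward corrector]\label{lem:backward}
For all $0\leq t\leq T$ we have $\psi^T(t)\leq2g_t^T(o)$.
\end{lemma}

\begin{proof}
Let $J_t(u):=2u(o)-\cE_t(u)$. For $t<T$ put $w:=g_t^T-g_{t+1}^T$. Expanding the
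square and using \eqref{eq:kolmogorov}, we find
\[
 J_t(g_t^T)-J_t(g_{t+1}^T)
 =2\pair{\delta_o-\Delta_tg_{t+1}^T}{w}-\cE_t(w)
 =2\norm{w}_t^2-\cE_t(w).
\]
This is nonnegative by \eqref{eq:parity}. Moreover $J_t\geq J_{t+1}$ by
\eqref{eq:mono}. Therefore
$J_t(g_t^T)\geq J_{t+1}(g_{t+1}^T)\geq\dots\geq J_T(0)=0$.
\end{proof}

We now close the two estimates against each other.

\begin{prop}\label{prop:absorb}
For all $0\leq s\leq T$ we have $g_s^T(o)\leq4G_T$ and $\psi^T(s)\leq8G_T$.
\end{prop}

\begin{proof}
By \eqref{eq:pairing}, \eqref{eq:dual} and Lemmas \ref{lem:forward} and
\ref{lem:backward},
\begin{align*}
 g_s^T(o)&=G_T-G_s+\pair{\delta_o-\mu_s}{g_s^T}\\
 &\leq G_T-G_s+\sqrt{\varphi(s)\,\psi^T(s)}
 \leq G_T-G_s+2\sqrt{G_s\,g_s^T(o)} .
\end{align*}
This can be written as $\bigl(\sqrt{g_s^T(o)}-\sqrt{G_s}\bigr)^2\leq G_T$.
Hence $\sqrt{g_s^T(o)}\leq\sqrt{G_s}+\sqrt{G_T}\leq2\sqrt{G_T}$. The bound on
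$\psi^T(s)$ then follows from Lemma \ref{lem:backward}.
\end{proof}

The next estimate allows us to move the target. It involves the network only at
the \emph{first} time of the sum.

\begin{prop}\label{prop:target}
For every finitely supported signed measure $\rho$ and all $0\leq r<T$,
\[
 \biggl|\sum_{t=r}^{T-1}\pair{\rho}{f_t}\biggr|
 \leq2\sqrt{2G_T}\,\norm{\rho}_{-1,r}.
\]
\end{prop}

\begin{proof}
Let $S$ denote the sum and let $b:=\norm{\rho}_{-1,r}$. We may assume
$0<b<\infty$. Apply \eqref{eq:forwardgen} with $\eta=\delta_o+a\rho$, where
$a\in\mathbb R$. Its left-hand side is nonnegative, and
$\norm{\eta-\mu_r}_{-1,r}\leq\sqrt{2G_r}+|a|b$ by \eqref{eq:forward}. Thus
\[
 -2aS\leq\bigl(\sqrt{2G_r}+|a|b\bigr)^2+2(G_T-G_r)
 \leq\bigl(\sqrt{2G_T}+|a|b\bigr)^2 .
\]
To conclude, choose $|a|=\sqrt{2G_T}/b$, with sign opposite to that of $S$.
\end{proof}

\subsection{Long-time behaviour of the Green function}

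\begin{proof}[Proof of Theorem \ref{thm:green}]
Let $q(s,x):=\bbP_{s,x}(X_t=o\text{ for some }t\geq s)$. The strong Markov
property at the first visit to $o$ and Proposition \ref{prop:absorb} give
\begin{equation}\label{eq:hit}
 g_s^T(x)\leq q(s,x)\max_{s\leq r\leq T}g_r^T(o)\leq4\,q(s,x)\,G_T .
\end{equation}
This proves \eqref{eq:restart}.

Now let $x\in K_s$ and $T>s$. The measure $\delta_x-\mu_s$ has mass zero and
finite support in $K_s$, so its norm $\norm{\cdot}_{-1,s}$ is finite. By
\eqref{eq:pairing} and Proposition \ref{prop:absorb},
\[
 |g_s^T(x)-G_T|\leq G_s+|\pair{\delta_x-\mu_s}{g_s^T}|
 \leq G_s+\norm{\delta_x-\mu_s}_{-1,s}\sqrt{8G_T}.
\]
We have $|\sqrt a-\sqrt b|\leq|a-b|/\sqrt b$ for $a\geq0$ and $b>0$, and
$G_T\geq G_1>0$. This proves \eqref{eq:ratio} for $y=o$.

To change the target, let $z\in K_s$. Apply Proposition \ref{prop:target} to
the shifted family with distinguished vertex $x$, taking $r=0$ and
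$\rho=\delta_z-\delta_x$. We obtain
\[
 |\Gamma_s^T(x,z)-\Gamma_s^T(x,x)|
 \leq2\sqrt{2\Gamma_s^T(x,x)}\;\norm{\delta_z-\delta_x}_{-1,s}.
\]
Hence $\sqrt{\Gamma_s^T(x,z)}-\sqrt{\Gamma_s^T(x,x)}$ is bounded uniformly in
$T$. Using this for $z=y$ and for $z=o$ gives \eqref{eq:ratio} in general.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thomson}]
(i) Since $\mu_t$ is a probability measure on $K_t$, the Cauchy--Schwarz
inequality gives $\norm{f_t}_t^2\geq1/\vol(t)$. Now use \eqref{eq:forward}.

(ii) Write $\delta_o=\nu_t+\sum_{r=0}^t(\nu_{r-1}-\nu_r)$, pair with $f_t$, and
sum over $t<T$. This gives
\[
 G_T=\sum_{t<T}\pair{\nu_t}{f_t}
 +\sum_{r<T}\;\sum_{t=r}^{T-1}\pair{\nu_{r-1}-\nu_r}{f_t}.
\]
We bound the first term by the Cauchy--Schwarz inequality and
\eqref{eq:forward}, and the second by Proposition \ref{prop:target}. We get
\[
 G_T\leq\sqrt{2G_T}\,\biggl[
 \biggl(\sum_{t<T}\sum_x\frac{\nu_t(x)^2}{\pi_t(x)}\biggr)^{1/2}
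 +2\sum_{r<T}\norm{\nu_r-\nu_{r-1}}_{-1,r}\biggr].
\]
As $0<G_T<\infty$, we may divide by $\sqrt{2G_T}$ to obtain \eqref{eq:thomson}.

(iii) If $R_0<\infty$, then \eqref{eq:dual} and Lemma \ref{lem:backward} give
$G_T^2=g_0^T(o)^2\leq R_0\,\psi^T(0)\leq2R_0G_T$. This is the upper bound. For
the lower bound we may assume $G_\infty<\infty$. Then $\norm{f_t}_t\to0$ by
\eqref{eq:forward}. Since $\mu_t(x)^2\leq\pi_t(x)\norm{f_t}_t^2$, assumption
\ref{H2} implies $\mu_t(x)\to0$ for each $x$. For finitely supported $u$,
\[
 2u(o)-2\pair{\mu_T}{u}-\cE_\infty(u)\leq\varphi(T)\leq2G_\infty .
\]
Let $T\to\infty$ and then take the supremum over $u$.
\end{proof}

\subsection{The dichotomy}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Suppose first that $G_\infty<\infty$. Vertices outside $K_\infty$ are never
visited. Given $y\in K_\infty$, choose $s$ with $y\in K_s$. The variable $X_s$
takes finitely many values $x\in K_s$, and for each of them
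$\sup_T\Gamma_s^T(x,y)<\infty$ by \eqref{eq:ratio}. So the expected number of
visits to $y$ is finite, and the walk is transient.

Suppose now that $G_\infty=\infty$. Let $(\cF_s)$ be the filtration of the
walk. For $y\in V$ let
\[
 A_s(y):=\{X_t=y\text{ for some }t\geq s\},\qquad A(y):=\bigcap_sA_s(y).
\]
The events $A_s(y)$ decrease to $A(y)$. By L\'evy's zero--one law and dominated
convergence for conditional expectations,
\begin{equation}\label{eq:levy}
 \bbP\bigl(A_s(y)\mid\cF_s\bigr)\longrightarrow\mathbf 1_{A(y)}
 \qquad\text{almost surely as }s\to\infty .
\end{equation}
For $x\in K_s$, Theorem \ref{thm:green} gives $g_s^T(x)/G_T\to1$. Then
\eqref{eq:hit} forces $q(s,x)\geq1/4$. Since $X_s\in K_s$, we have
$\bbP(A_s(o)\mid\cF_s)=q(s,X_s)\geq1/4$ for every $s$. By \eqref{eq:levy}, the
event $A(o)$ is almost sure.

Finally let $y\in K_\infty$, and fix a path from $o$ to $y$ that is present
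from some time $s_0$ on. By \ref{H1} and \ref{H2}, a walk that is at $o$ at a
time $s\geq s_0$ follows this path with probability at least some
$\varepsilon>0$ independent of $s$. Hence, almost surely,
$\bbP(A_s(y)\mid\cF_s)\geq\varepsilon$ for infinitely many $s$. By
\eqref{eq:levy}, $A(y)$ is almost sure too.
\end{proof}

\subsection{Growing domains}

\begin{proof}[Proof of Theorem \ref{thm:domains}]
Take $V=\Z^d$ and $o=0$. Let $c_t$ be the indicator of the edges of $D_t$, with
a unit loop at each vertex outside $D_t$. Assumptions \ref{H1} and \ref{H2}
hold, and $1\leq\pi_t\leq2d$. The expectation in \eqref{eq:domains} therefore
lies between $G_T$ and $2d\,G_T$. Since $\vol(t)\leq2d|D_t|$, the lower bound
follows from \eqref{eq:volume}.

For the upper bound let $Q_0:=\{0\}$ and
$Q_j:=\{-2^{j-1},\dots,2^{j-1}\}^d$ for $j\geq1$. Let $m_j$ be the uniform
probability measure on $Q_j$, and let $j(t)$ be the largest $j$ with
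$Q_j\subseteq[-r(t),r(t)]^d$. Then $j(t)$ is nondecreasing and
$|Q_{j(t)}|\geq(1+r(t))^d$. We apply \eqref{eq:thomson} with
$\nu_t:=m_{j(t)}$, noting that $\nu_{-1}=\delta_o=m_0$. First,
\begin{equation}\label{eq:wait}
 \sum_x\frac{\nu_t(x)^2}{\pi_t(x)}\leq\frac1{|Q_{j(t)}|}
 \leq\frac1{(1+r(t))^d}.
\end{equation}
Next, let $1\leq j\leq j(t)$, so that all edges of $Q_j$ belong to $D_t$. Given
$u$, put $\bar u:=\pair{m_j}{u}$. The Poincar\'e inequality on a discrete cube
states that
\[
 \sum_{x\in Q_j}(u(x)-\bar u)^2
 \leq C\,4^j\sum_{\{x,y\}\text{ edge of }Q_j}(u(x)-u(y))^2 .
\]
Here and below $C$ depends only on $d$. By Jensen's inequality,
\[
 \pair{m_{j-1}-m_j}{u}^2=\pair{m_{j-1}}{u-\bar u}^2
 \leq\frac1{|Q_{j-1}|}\sum_{x\in Q_j}(u(x)-\bar u)^2
 \leq C\,2^{-j(d-2)}\,\cE_t(u).
\]
Thus $\norm{m_j-m_{j-1}}_{-1,t}\leq C\,2^{-j(d-2)/2}$ whenever
$1\leq j\leq j(t)$. With $j(-1):=0$, the difference $\nu_t-\nu_{t-1}$ is the sum
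of $m_j-m_{j-1}$ over $j(t-1)<j\leq j(t)$, and each $j$ occurs for at most one
$t$. Since $d\geq3$,
\begin{equation}\label{eq:jumps}
 \sum_{t\geq0}\norm{\nu_t-\nu_{t-1}}_{-1,t}
 \leq C\sum_{j\geq1}2^{-j(d-2)/2}<\infty .
\end{equation}
Inserting \eqref{eq:wait} and \eqref{eq:jumps} into \eqref{eq:thomson} proves
the upper bound in \eqref{eq:domains}. The criteria for recurrence and
transience now follow from Theorem \ref{thm:dichotomy}.

Finally, under \eqref{eq:sandwich} we regard $D_t$ as an induced subgraph and
take $r(t)=\lfloor h(t)/\sqrt d\rfloor$. Then $1+r(t)\geq h(t)/\sqrt d$ and
$|D_t|\leq(2A+1)^dh(t)^d$. Because $h$ is monotone, $\sum_th(t)^{-d}$ and
$\int_0^\infty h(t)^{-d}\,\mathrm dt$ converge or diverge together. This proves
\eqref{eq:conj}.
\end{proof}

\begin{remark}
The lattice structure enters only through \eqref{eq:jumps}. Let
$\{o\}=Q_0\subseteq Q_1\subseteq\cdots$ be finite connected graphs whose
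Poincar\'e constants $\Lambda_j$, defined as above with $\Lambda_j$ in place of
$C4^j$, satisfy $\sum_{j\geq1}(\Lambda_j/|Q_{j-1}|)^{1/2}<\infty$. Let $(D_t)$
be growing connected graphs of bounded degree, each with an edge at $o$. Assume
that $Q_{j(t)}\subseteq D_t$ and $|D_t|=O(|Q_{j(t)}|)$ for a nondecreasing
function $j(t)$. The same proof shows that the walk is recurrent if
$\sum_t|D_t|^{-1}=\infty$ and transient otherwise.
\end{remark}

\subsection{Comparison of networks}

\begin{proof}[Proof of Theorem \ref{thm:rayleigh}]
Unprimed objects refer to $(c_t)$. The measure $\mu_{t+1}$ is supported in
$K_t$, where $\pi_{t+1}\geq\pi_t$. Moreover $\mu_{t+1}/\pi_t=P_tf_t$, and $P_t$
is a contraction of $\ell^2(\pi_t)$. Hence
$\norm{f_{t+1}}_{t+1}\leq\norm{P_tf_t}_t\leq\norm{f_t}_t$.

Let $t_0:=0$ and $t_k:=2^{k-1}$ for $k\geq1$, and set
\[
 a_k:=(t_{k+1}-t_k)\,\norm{f_{t_k}}_{t_k}^2 .
\]
We use the laws of the first walk as targets for the second one: put
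$\nu_t:=\mu_{t_k}$ for $t_k\leq t<t_{k+1}$. On the support of $\mu_{t_k}$ we
have $\pi_{t_k}\leq\pi_t\leq\pi_t'$ for $t\geq t_k$, so
\begin{equation}\label{eq:block}
 \sum_{t=t_k}^{t_{k+1}-1}\sum_x\frac{\nu_t(x)^2}{\pi'_t(x)}
 \leq\sum_{t=t_k}^{t_{k+1}-1}\sum_x\frac{\mu_{t_k}(x)^2}{\pi_t(x)}\leq a_k .
\end{equation}
Next apply \eqref{eq:forwardgen} between the times $t_k$ and $t_{k+1}$, with
$\eta=\mu_{t_k}$. Using
$2\pair{\eta}{f_t}-\norm{f_t}_t^2\leq\sum_x\eta(x)^2/\pi_t(x)$ and
\eqref{eq:block}, we get
\[
 \norm{\mu_{t_{k+1}}-\mu_{t_k}}_{-1,t_{k+1}}^2\leq a_k .
\]
The same bound holds for the dual norm of $c'_{t_{k+1}}$, which is smaller.
Since $\nu_0=\nu_{-1}$, inequality \eqref{eq:thomson} for $(c_t')$ gives
\begin{equation}\label{eq:sqrtsum}
 G_T'\leq2\biggl[\Bigl(\sum_{k:\,t_k<T}a_k\Bigr)^{1/2}
 +2\sum_{k:\,t_k<T}\sqrt{a_k}\biggr]^2
 \leq18\Bigl(\sum_{k:\,t_k<T}\sqrt{a_k}\Bigr)^2 .
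\end{equation}
For $k\geq1$ we have $t_{k+1}-t_k\leq2(t_k-t_{k-1})$. As $\norm{f_t}_t$ is
nonincreasing, it follows that $a_k\leq2\sum_{t_{k-1}<t\leq t_k}\norm{f_t}_t^2$.
Together with $a_0=\norm{f_0}_0^2$ and \eqref{eq:forward}, this yields
$\sum_{k:\,t_k<T}a_k\leq4G_T$. There are at most $2+\log_2T$ indices $k$ with
$t_k<T$, so \eqref{eq:rayleigh} follows from \eqref{eq:sqrtsum} by the
Cauchy--Schwarz inequality.

Finally, \eqref{eq:margin} implies $\sqrt{a_k}=O(k^{-1-\varepsilon/2})$. Then
$G'_\infty<\infty$ by \eqref{eq:sqrtsum}, and Theorem \ref{thm:dichotomy} gives
transience.
\end{proof}

\end{document}
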